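\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\A{{\mathcal A}}
\def\Hom{\operatorname{Hom}}
\let\ep\varepsilon
\let\geq\geqslant
\let\leq\leqslant

\begin{document}

\title[Zariski pairs with abelian fundamental group]
{Zariski pairs of arrangements with abelian fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the intersection lattice and the fundamental group together do not determine the homotopy type of the complement of a complex hyperplane arrangement. Two arrangements of ten planes in $\PP^3$, with normal crossings outside twelve quadruple points, have the same lattice and the fundamental group $\Z^9$, but their second homotopy groups are different modules. A single lattice of this kind can carry arbitrarily many homotopy types. There are also pairs whose universal covers are as highly connected as one wishes.
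\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

We start with the question and its background. Let $U$ be the complement of an arrangement $\A$ of hyperplanes in the complex projective space $\PP^n$. The cohomology ring of $U$ depends only on the intersection lattice of $\A$, \cite{OS}. One would like to know what else is needed to recover the homotopy type.

\smallskip
\noindent
{\it The lattice and the homotopy groups.}
\\
(a) {\it The fundamental group.}
Rybnikov found two line arrangements with the same lattice and different fundamental groups, \cite{Ry, ACCM}. There is also such a pair of thirteen lines defined over $\Q$, \cite{GV, AGV}. In all examples known to us in which the lattice fails to determine the homotopy type, it already fails to determine $\pi_1$.
\\
(b) {\it Higher homotopy groups.}
If the hyperplanes are in general position, then by Hattori's theorem $U$ is homotopy equivalent to the $n$-skeleton of a torus, \cite{H}. Papadima and Suciu studied the first nonzero higher homotopy group of a hypersolvable arrangement as a module over $\pi_1$, and computed its coinvariants from the lattice, \cite{PS}. Further results in this direction are in \cite{DP, MMP}. For divisors which have normal crossings outside finitely many points, Libgober related the module $\pi_{n-1}(U)$ to the position of these points, \cite{L2}.

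These results leave open whether the higher homotopy of an arrangement contains anything which is not in the lattice and the fundamental group. The first case beyond Hattori's theorem is that of planes in $\PP^3$, no three through a line and no five through a point. Here $\pi_1(U)$ is free abelian, and one asks whether the lattice determines the $\pi_1$-module $\pi_2(U)$.

\smallskip
\noindent
{\it A tetrahedron and a hexagon.}
\\
We show that it does not. For $\ep=\pm1$, let $\A_\ep$ consist of the four coordinate planes in $\PP^3$ and the six planes given by the forms
\begin{equation}
\label{forms}
\begin{aligned}
f_0&=x_1+x_2+x_3+x_4, & f_3&=24x_1+2x_2+3x_3+4x_4,\\
f_1&=2x_1+2x_2+x_3+x_4, & f_4&=12\ep x_1+\ep x_2+3x_3+4x_4,\\
f_2&=6x_1+2x_2+3x_3+x_4,\quad & f_5&=4x_1+\ep x_2+\ep x_3+4x_4 .
\end{aligned}
\end{equation}
The two arrangements have the same lattice and the fundamental group $\Z^9$. No isomorphism of the fundamental groups makes their second homotopy groups isomorphic modules. The dimension three is the least possible, since a line arrangement with abelian fundamental group is in general position.

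To see the difference we use the local system of the function $\sqrt{x_1x_2x_3x_4}$. It extends over the six planes, so its cohomology can be computed by residues along them. In the relevant degree the residue complex is the incidence matrix of a hexagon with signs on its edges. The product of the signs is $\ep$, and the lattice does not see it.

The closest earlier construction is that of Artal Bartolo, who described a part of the twisted $H^1$ of a line arrangement by an intersection matrix twisted along cycles of unramified lines, \cite{A}. The holonomy along such a cycle is the linking invariant of \cite{AFG}, which distinguishes the pairs of \cite{GV}. Our sign is an analog of that holonomy for cycles of planes.

\smallskip
Section \ref{sec local} collects the tools for local systems on nearly generic arrangements. Section \ref{sec tetra} introduces tetrahedral arrangements, whose lattices are encoded by colored graphs. In Section \ref{sec res}, we compute their second cohomology with coefficients in the square root.

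In Section \ref{sec pi2}, we turn this computation into a statement about homotopy types. The main result is Theorem \ref{thm main}, on the arrangements \eqref{forms}. Theorem \ref{thm many} gives arbitrarily many homotopy types with one lattice and one abelian fundamental group. In Section \ref{sec series}, we pass to higher dimensions. Theorem \ref{thm high} shows that there is no $k$ for which the lattice and the $k$-th Postnikov stage always determine the homotopy type.

\section{Local systems on nearly generic arrangements}
\label{sec local}

\subsection{Characters}

Let $\A$ be an arrangement of at least $n+1$ hyperplanes in $\PP^n$ with complement $U=U(\A)$. A {\it character} is a map $\chi:\A\to\C^\times$ with $\prod_H\chi(H)=1$. The same letter denotes the rank one local system on $U$ with monodromy $\chi(H)$ around $H$. Every rank one local system has this form. A hyperplane $H$ is {\it ramified} if $\chi(H)\ne1$. The local system extends to the complement of the ramified hyperplanes. A point $q$ is {\it resonant} if $\prod_{H\ni q}\chi(H)=1$. We write $U_q$ for the intersection of $U$ with a small ball around $q$.

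We call $\A$ {\it nearly generic} if any $n$ of its hyperplanes meet in exactly one point and no $n+2$ have a common point. The points lying on $n+1$ hyperplanes are then called {\it special}. Away from them $\A$ has normal crossings. If there are no special points, $\A$ is {\it generic}.

We use three classical theorems.
\begin{enumerate}
\item[(i)] If $\A$ is generic, then $U$ is homotopy equivalent to the $n$-skeleton of the torus $(S^1)^{|\A|-1}$ with its standard cells, \cite{H}.
\item[(ii)] If $\Lambda$ is a general linear subspace of dimension $m$, then the inclusion $U\cap\Lambda\to U$ induces isomorphisms of homotopy groups, and of cohomology groups with local coefficients, in degrees less than $m$, \cite{HL}.
\item[(iii)] If two arrangements are joined by a smooth path of arrangements with constant lattice, then their complements are homeomorphic by a map which matches the meridians, \cite{Ra}.
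\end{enumerate}

\subsection{Restriction to a ramified hyperplane}

The next lemma is proved by the argument of \cite{L1, CDO}.

\begin{lem}
\label{lem restr}
Let $\A$ be nearly generic, $\chi$ a character, and $H$ a ramified hyperplane. Then $H^i(U,\chi)=0$ for $i<n-1$, and the restriction
\[
H^{n-1}(U,\chi)\to\bigoplus_q H^{n-1}(U_q,\chi)
\]
is injective, where $q$ runs over the resonant special points of $H$. Every summand is one-dimensional.
\end{lem}

\begin{proof}
The embedding $j:U\to\PP^n$ is affine, so $K=Rj_*\chi[n]$ is perverse. Since $\PP^n-H$ is affine, Artin's vanishing theorem gives $H^i_c(\PP^n-H,K)=0$ for $i<0$, see \cite[Chapter 5]{Di}. Hence $H^i(\PP^n,K)\to H^i(H,K)$ is injective for $i<0$. The stalks of $K$ at the normal crossing points of $H$ vanish, because $\chi(H)\neq1$. Thus for $i<n$ the group $H^i(U,\chi)$ embeds in the sum of the groups $H^i(U_q,\chi)$ over the special points of $H$.

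In particular, a nontrivial character of a generic arrangement has cohomology only in the top degree. For $n+2$ generic hyperplanes in $\PP^n$ this cohomology is one-dimensional, since the Euler characteristic is $(-1)^n$.

If $q$ is special, then $U_q$ is homotopy equivalent to $\C^\times\times P_q$, where $P_q$ is the complement of $n+1$ generic hyperplanes in $\PP^{n-1}$. If $q$ is not resonant, the monodromy along $\C^\times$ is nontrivial and $H^\bullet(U_q,\chi)=0$. If $q\in H$ is resonant, then $\chi$ comes from a nontrivial local system on $P_q$. By the previous paragraph, $H^i(U_q,\chi)$ is zero for $i<n-1$ and one-dimensional for $i=n-1$.
\end{proof}

\subsection{Residues}

Let $X$ be a smooth variety, $L$ a local system on $X$, and $D=D_1\cup\dots\cup D_s$ a divisor with normal crossings and smooth components. Put $D_I=\bigcap_{i\in I}D_i$. The residue maps identify the Leray spectral sequence of $X-D\subset X$ with
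\begin{equation}
\label{ss}
E_2^{p,r}=\bigoplus_{|I|=r}H^p(D_I,L)\ \Longrightarrow\ H^{p+r}(X-D,L),
\end{equation}
where $d_2$ is the alternating sum of the Gysin maps, cf. \cite[\S3]{De}. For smooth $D$ this is the exact sequence
\begin{equation}
\label{gysin}
\dots\to H^{i-2}(D,L)\to H^i(X,L)\to H^i(X-D,L)\to H^{i-1}(D,L)\to\dots
\end{equation}
We apply it to manifolds $X$ obtained from $U$ by adding divisors over which the local system extends, among them exceptional divisors over resonant points. For such manifolds and their residue complexes see \cite[Sections 2 and 5]{FSV}.

\subsection{The second homotopy group}

\begin{lem}
\label{lem pi2}
Let $\A$ be nearly generic in $\PP^3$. Then $\pi=\pi_1(U)$ is free abelian of rank $|\A|-1$, and for every $\chi\ne1$ we have
\[
H^2(U,\chi)\simeq\Hom_\pi(\pi_2(U),\chi).
\]
\end{lem}

\begin{proof}
A general plane section of $\A$ is generic, so the first claim follows from (i) and (ii). The spectral sequence of the universal cover gives an exact sequence
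\[
H^2(\pi,\chi)\to H^2(U,\chi)\to\Hom_\pi(\pi_2(U),\chi)\to H^3(\pi,\chi).
\]
A nontrivial character of a free abelian group has no cohomology.
\end{proof}

\section{Tetrahedral arrangements}
\label{sec tetra}

\subsection{Colored graphs}

Let $R_i\subset\PP^3$ be the plane $x_i=0$, and let $T\simeq(\C^\times)^3$ be the complement of $R_1\cup\dots\cup R_4$. For $a\in(\C^\times)^4$, let $S_a$ be the plane $\sum a_ix_i=0$. Vectors are multiplied and divided coordinatewise. A finite set $V\subset(\C^\times)^4$ is {\it admissible} if
\begin{enumerate}
\item[(1)] for distinct $a,b\in V$, the coordinates of $b/a$ either are pairwise distinct or take two different values, each of them twice;
\item[(2)] all minors of order $3$ and $4$ of the matrix with rows $a\in V$ are nonzero.
\end{enumerate}
In the second case of (1) we join $a$ and $b$ by an edge. The {\it color} of the edge is the partition of $\{1,2,3,4\}$ by the values of $b/a$. It is one of $12|34$, $13|24$, $14|23$. We get a graph $\Gamma(V)$ with colored edges. Two edges at one vertex have different colors, since otherwise their three ends would span a space of dimension two.

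The {\it tetrahedral arrangement} $\A(V)$ consists of $R_1,\dots,R_4$ and the planes $S_a$, $a\in V$. If $a,b$ are joined by an edge of color $ij|kl$, then $S_a\cap S_b$ is the line
\begin{equation}
\label{diag}
a_ix_i+a_jx_j=a_kx_k+a_lx_l=0 .
\end{equation}
Exactly two points of this line lie outside $T$. One is on $R_i\cap R_j$ and the other is on $R_k\cap R_l$.

\begin{lem}
\label{lem lattice}
The arrangement $\A(V)$ is nearly generic. Its special points are the two points just described for each edge. Hence its lattice is determined by the colored graph $\Gamma(V)$.
\end{lem}

\begin{proof}
Four planes of $\A(V)$ have a common point if and only if the corresponding minor of the matrix vanishes. So the dependent quadruples are the sets $\{S_a,S_b,R_i,R_j\}$, where $ab$ is an edge and $ij$ is a block of its color. Two such sets share at most two planes. Three planes through a line, or five planes through a point, would give two dependent quadruples sharing three planes.
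\end{proof}

\subsection{Forests and disjoint unions}

\begin{lem}
\label{lem forest}
Suppose that two admissible sets have the same colored graph and that this graph is a forest. Then corresponding characters of the two arrangements have isomorphic cohomology in every degree.
\end{lem}

\begin{proof}
Choose a root in each tree. A set with the given graph is determined by the vectors at the roots and by the two values of $b/a$ for every edge $ab$. These parameters range over a torus. The admissible sets having exactly the given graph form a Zariski open subset of that torus, which is connected. Apply Lemma \ref{lem lattice} and (iii).
\end{proof}

\begin{lem}
\label{lem union}
Let $V,V'$ be admissible. For $t$ in a nonempty Zariski open subset of $(\C^\times)^4$, the set $V\cup tV'$ is admissible, and its graph is the disjoint union of $\Gamma(V)$ and $\Gamma(V')$.
\end{lem}

\begin{proof}
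We must show that a minor with rows from both $V$ and $tV'$ is a nonzero polynomial in $t$. In its Laplace expansion along the rows from $tV'$, different terms are multiples of different monomials. So it suffices to divide the columns between the two groups of rows in such a way that both minors are nonzero. Only a group of two rows imposes a restriction: it excludes the blocks of at most one color. With three columns this excludes at most one of the three choices. With four columns and two groups of two rows, at least one of the three colors remains.
\end{proof}

\subsection{Two hexagons}

Let $v_j$ be the vector of coefficients of the form $f_j$ in \eqref{forms}, where $j\in\Z/6$. Put $V_\ep=\{v_0,\dots,v_5\}$ and $S_j=S_{v_j}$, so that $\A_\ep=\A(V_\ep)$. For $j=0,\dots,5$, the ratios $v_{j+1}/v_j$ are
\begin{equation}
\label{ratios}
\begin{gathered}
(2,2,1,1),\qquad (3,1,3,1),\qquad (4,1,1,4),\\
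(\ep/2,\ep/2,1,1),\qquad (\ep/3,1,\ep/3,1),\qquad (1/4,\ep,\ep,1/4).
\end{gathered}
\end{equation}

\begin{lem}
\label{lem hex}
Both sets $V_\ep$ are admissible. Their common graph is a hexagon whose edges have the colors $12|34$, $13|24$, $14|23$, $12|34$, $13|24$, $14|23$, in this order.
\end{lem}

\begin{proof}
For each of the nine pairs not listed in \eqref{ratios}, the four coordinates of the ratio have different absolute values. This proves (1) and determines the graph.

Three rows have all their minors of order $3$ nonzero if and only if the three planes meet in a single point and this point lies in $T$. This holds if two of the rows form an edge. Indeed, a third plane through one of the two points of the line \eqref{diag} outside $T$ would give two adjacent edges of the same color. The remaining triples are $v_0,v_2,v_4$ and $v_1,v_3,v_5$. Up to sign, their minors are
\[
7-2\ep,\quad 24\ep-3,\quad 16+7\ep,\quad 12-15\ep
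\]
and
\[
16-5\ep,\quad 68-16\ep,\quad 152-16\ep,\quad 26\ep-16 .
\]

Four vertices of the hexagon either form two opposite edges or contain three consecutive vertices. Opposite edges have the same color, and their lines \eqref{diag} are disjoint because $v_{j+3}/v_j$ has distinct coordinates. The table gives the point $p_j=S_{j-1}\cap S_j\cap S_{j+1}$ and the values of the other three forms at it.
\[
\begin{array}{c|c|ccc}
j&p_j&f_{j+2}&f_{j+3}&f_{j+4}\\ \hline
0&(1,-1,1,-1)&6&21&11\ep-1\\
1&(1,-1,-2,2)&24&11\ep+2&12-3\ep\\
2&(1,3,-2,-6)&15\ep-30&\ep-20&-4\\
3&(1,-12,8,-6)&-20-4\ep&-9&-20\\
4&(\ep,-12\ep,-4,3)&-11\ep-1&-22\ep-1&-18\ep-9\\
5&(1,4\ep,-4\ep,-1)&1+4\ep&5-4\ep&20-4\ep
\end{array}
\]
No value is zero, so all minors of order $4$ are nonzero.
\end{proof}

\section{Residue complex of a tetrahedral arrangement}
\label{sec res}

\subsection{The sign of a cycle}

Let $ab$ be an edge of $\Gamma(V)$, and let $g(a,b)$ be the product of the two values taken by the coordinates of $b/a$. Then
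\[
g(a,b)^2=\frac{b_1b_2b_3b_4}{a_1a_2a_3a_4}.
\]
Hence the product of the numbers $g(a,b)$ along a cycle of $\Gamma(V)$ is $\pm1$. We call it the {\it sign} of the cycle. A connected component of $\Gamma(V)$ is {\it balanced} if all its cycles have sign $+1$. Signs do not change when $V$ is replaced by $tV$. By \eqref{ratios}, the sign of the hexagon $\Gamma(V_\ep)$ is
\[
2\cdot3\cdot4\cdot\frac\ep2\cdot\frac\ep3\cdot\frac\ep4=\ep .
\]

\subsection{Diagonals of a quadrilateral}

Let $\rho$ be the character with $\rho(R_i)=-1$ and $\rho(S_a)=1$. It is a local system on $T$. The corresponding unramified double cover $\tilde T$ is given by $w^2=x_1x_2x_3x_4$, where $w$ has degree two. For $Z\subset T$, we identify $H^\bullet(Z,\rho)$ with the anti-invariant part of the cohomology of the preimage $\tilde Z$.

For every $a\in V$ choose a square root $\kappa_a$ of $a_1a_2a_3a_4$. Fix $a$ and put $y_i=a_ix_i$. The surface $P_a=S_a\cap T$ is the complement of four generic lines, and $\tilde P_a$ is given by
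\[
y_1+y_2+y_3+y_4=0,\qquad (\kappa_aw)^2=y_1y_2y_3y_4 .
\]
By Lemma \ref{lem restr}, $H^\bullet(P_a,\rho)$ is one-dimensional and lies in degree $2$.

Let $\ell_1,\ell_2,\ell_3\subset P_a$ be the lines \eqref{diag} of colors $12|34$, $13|24$, $14|23$. Over each of them the cover splits into two curves:
\[
\ell_1^\pm:\ \kappa_aw=\pm y_1y_3,\qquad
\ell_2^\pm:\ \kappa_aw=\pm y_1y_4,\qquad
\ell_3^\pm:\ \kappa_aw=\pm y_1y_2 .
\]

\begin{lem}
\label{lem diag}
The class $[\ell_i^+]-[\ell_i^-]\in H^2(P_a,\rho)$ is nonzero and does not depend on $i$.
\end{lem}

\begin{proof}
The functions $y_1/(y_1+y_2)$ and $y_3/(y_3+y_4)$ identify $P_a-\ell_1$ with $(\C-\{0,1\})^2$, and $\rho$ is nontrivial on both factors. Thus $H^1(P_a-\ell_1,\rho)=0$. By \eqref{gysin}, the Gysin map $H^0(\ell_1,\rho)\to H^2(P_a,\rho)$ is injective. Its image is spanned by $[\ell_1^+]-[\ell_1^-]$.

On $\tilde P_a$ we have
\[
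(\kappa_aw-y_1y_4)(\kappa_aw+y_1y_4)=y_1y_4(y_1+y_2)(y_1+y_3).
\]
The two factors on the left have no common zero, and $y_4=-y_3$ on $\ell_1$. So their ratio is a rational function with divisor $\ell_1^-+\ell_2^+-\ell_1^+-\ell_2^-$. This shows that the classes for $i=1$ and $i=2$ are equal. The cyclic permutation $y_2\mapsto y_3\mapsto y_4\mapsto y_2$ gives the equality for $i=2$ and $i=3$.
\end{proof}

We denote this class by $c_a$.

\subsection{Second cohomology}

\begin{thm}
\label{thm graph}
Let $V$ be admissible, and let $\Gamma(V)$ have $e$ edges and $\beta$ balanced components. Then
\[
\dim H^2(U(\A(V)),\rho)=e-|V|+\beta .
\]
\end{thm}

\begin{proof}
The special points lie outside $T$, so the surfaces $P_a$ have normal crossings in $T$. Consider the spectral sequence \eqref{ss} with $X=T$. We have $E_2^{p,0}=H^p(T,\rho)=0$ for all $p$, and $E_2^{1,1}=0$. Therefore
\[
H^2(U,\rho)=\ker\Big(d_2:\bigoplus_{\{a,b\}}H^0(P_a\cap P_b,\rho)\to\bigoplus_a\C\,c_a\Big).
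\]
If $ab$ is not an edge, the line $S_a\cap S_b$ meets the planes $R_i$ in four different points, and $H^0(P_a\cap P_b,\rho)=0$.

If $ab$ is an edge, then $P_a\cap P_b$ is the line $\ell_i$ of both $P_a$ and $P_b$ for the same $i$, and $H^0(P_a\cap P_b,\rho)$ is one-dimensional. The monomial which defines $\ell_i^+$ contains one variable from each block of the color. So it is multiplied by $g(a,b)$ when $a$ is replaced by $b$. Thus the curves $\ell_i^+$ defined by $a$ and by $b$ coincide or are opposite according to the sign
\[
\sigma(a,b)=g(a,b)\,\kappa_a/\kappa_b=\pm1 .
\]
By Lemma \ref{lem diag}, $d_2$ sends a generator of $H^0(P_a\cap P_b,\rho)$ to $c_a-\sigma(a,b)c_b$.

The product of the $\sigma(a,b)$ along a cycle is the sign of the cycle. Hence a component of $\Gamma(V)$ contributes one dimension to the cokernel of $d_2$ if it is balanced, and nothing otherwise. So $d_2$ has rank $|V|-\beta$.
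\end{proof}

Write $U_\ep=U(\A_\ep)$.

\begin{cor}
\label{cor rho}
We have $\dim H^2(U_{1},\rho)=1$ and $H^2(U_{-1},\rho)=0$.
\end{cor}

\section{Second homotopy groups}
\label{sec pi2}

A homotopy equivalence need not respect the meridians, so it might send $\rho$ to another character. For this reason we examine all characters of order two.

\subsection{Deletion of a plane}

\begin{lem}
\label{lem del}
Let $\A$ be a tetrahedral arrangement and $\chi$ a character. Let $S=S_a$ be an unramified plane and $H$ a ramified plane such that $S\cap H$ contains no resonant special point. Then
\[
H^2(U(\A),\chi)\simeq H^2(U(\A-\{S\}),\chi).
\]
\end{lem}

\begin{proof}
The other planes cut on $S$ a nearly generic arrangement of distinct lines. Let $D$ be its complement. Its resonant special points are the resonant special points of $\A$ lying on $S$. Lemma \ref{lem restr}, applied to the line $S\cap H$, gives $H^0(D,\chi)=H^1(D,\chi)=0$. Now use \eqref{gysin}.
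\end{proof}

\subsection{Characters ramified along the whole hexagon}

\begin{lem}
\label{lem all}
Let $\chi$ be a character of $\A_\ep$ of order two for which all six planes $S_j$ are ramified. Then $H^2(U_\ep,\chi)=0$.
\end{lem}

\begin{proof}
The number of ramified planes $R_i$ is $0$, $2$ or $4$.

Suppose that it is $0$. Apply \eqref{ss} to $X=\PP^3-\bigcup S_j$ and the divisors $R_i\cap X$. The planes $S_j$ form a generic arrangement, and they cut a generic arrangement on each $R_i$. Hence $E_2^{2,0}=E_2^{1,1}=0$. On a line $R_i\cap R_k$, the two special points account for four of the planes $S_j$. A fifth plane meets the line in a point with monodromy $-1$. Hence $E_2^{0,2}=0$.

Suppose that exactly two planes $R_i,R_k$ are ramified. The hexagon has a vertex $v_j$ at which neither edge has $ik$ as a block of its color. Each special point of $S_j$ lies on exactly three ramified planes, so it is not resonant. Apply Lemma \ref{lem restr} with $H=S_j$.

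Suppose that all ten planes are ramified. We use a positivity argument similar to the one used for one-forms in \cite{XYZ}. We may take real coefficients. Let $Y$ be the blow-up of $\PP^3$ at the twelve special points, $E_q$ the exceptional divisors, and $\tilde H$ the strict transforms of the planes. These divisors have normal crossings. All special points are resonant, so $\chi$ extends to $X=Y-\bigcup\tilde H$.

Each surface $P_q=E_q\cap X$ is the complement of four generic lines, with monodromy $-1$ around each line. So $H^1(P_q,\chi)=0$, and by \eqref{gysin} any class in $H^2(U_\ep,\chi)$ extends to a class $\xi\in H^2(X,\chi)$. All boundary divisors of $X$ and of $P_q$ are ramified. Hence on these manifolds the cohomology of $\chi$ equals its cohomology with compact supports. The square $\xi\cup\xi\in H^4_c(X,\R)$ therefore defines a class $\gamma\in H^4(Y,\R)$ which vanishes on every $\tilde H$. Put
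\[
b_q=\int_{E_q}\gamma=\int_{P_q}\xi\cup\xi .
\]
By Poincar\'e duality, the cup product is a nondegenerate form on the real line $H^2_c(P_q,\chi)$. The pairs $(P_q,\chi)$ are all isomorphic, so the sign of this form does not depend on $q$. Thus all nonzero $b_q$ have the same sign, and $b_q=0$ only if $\xi|_{P_q}=0$.

Let $h$ be the pullback to $Y$ of the class of a plane. Since $[\tilde H]=h-\sum_{q\in H}[E_q]$, we have $\gamma\cdot h=\sum_{q\in H}b_q$ for every $H\in\A_\ep$. Each special point lies on two of the four planes $R_i$ and on two of the six planes $S_j$. Summing over these two families we get
\[
4\,\gamma\cdot h=2\sum_qb_q=6\,\gamma\cdot h .
\]
So $\sum b_q=0$, and $\xi$ vanishes on every $P_q$. The part of $X$ over a small ball around $q$ retracts to $P_q$, so $\xi$ vanishes on every $U_q$. By Lemma \ref{lem restr}, it vanishes on $U_\ep$.
\end{proof}

\subsection{Ten planes}

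\begin{lem}
\label{lem other}
If $\chi\neq\rho$ has order two, then $H^2(U_1,\chi)\simeq H^2(U_{-1},\chi)$.
\end{lem}

\begin{proof}
If all planes $S_j$ are ramified, this follows from Lemma \ref{lem all}. Otherwise we find a plane $S_j$ which can be deleted from both arrangements by Lemma \ref{lem del}. The remaining graph is a path, and Lemma \ref{lem forest} finishes the proof.

Suppose that some but not all $S_j$ are ramified. The graph formed by the nonadjacent pairs of vertices of a hexagon is connected. So there are nonadjacent $v_j,v_k$ with $S_j$ unramified and $S_k$ ramified. The line $S_j\cap S_k$ contains no special point, and we take $H=S_k$.

Suppose that no $S_j$ is ramified. Then exactly two planes $R_i,R_k$ are ramified. Choose a vertex $v_j$ at which neither edge has $ik$ as a block of its color. Each special point of $S_j$ lies on exactly one ramified plane, so it is not resonant. We take $H=R_i$.
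\end{proof}

\begin{thm}
\label{thm main}
The arrangements $\A_1$ and $\A_{-1}$ are nearly generic and have isomorphic intersection lattices. Both complements have the fundamental group $\Z^9$. There is no isomorphism $\pi_1(U_1)\to\pi_1(U_{-1})$ under which the modules $\pi_2(U_1)$ and $\pi_2(U_{-1})$ become isomorphic. In particular, $U_1$ and $U_{-1}$ are not homotopy equivalent.
\end{thm}

\begin{proof}
The first two claims follow from Lemmas \ref{lem lattice}, \ref{lem hex} and \ref{lem pi2}. By Lemma \ref{lem pi2}, the sum of $\dim H^2(U_\ep,\chi)$ over all characters $\chi$ of order two depends only on the isomorphism class of the pair consisting of the group $\pi_1(U_\ep)$ and the module $\pi_2(U_\ep)$. By Corollary \ref{cor rho} and Lemma \ref{lem other}, this sum is larger by one for $\ep=1$ than for $\ep=-1$.
\end{proof}

The cohomology of a finite abelian cover is the sum of the cohomology groups of its characters, and the trivial character contributes the same for both values of $\ep$. So the proof gives the following statement.

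\begin{cor}
The second Betti numbers of the covers of $U_1$ and $U_{-1}$ with the group $H_1(U_\ep,\Z/2)$ differ by one.
\end{cor}

\subsection{Many homotopy types}

\begin{thm}
\label{thm many}
For every $r\geq1$ there are $r$ nearly generic arrangements of $6r+28$ planes in $\PP^3$, defined over $\Q$, with isomorphic intersection lattices, whose complements have the same free abelian fundamental group and are pairwise not homotopy equivalent. They are distinguished by the modules $\pi_2$.
\end{thm}

\begin{proof}
Put $m=r+4$ and let $5\leq s\leq m$. By Lemma \ref{lem union}, the union of general rational translates of $s$ copies of $V_1$ and $m-s$ copies of $V_{-1}$ is admissible. Its colored graph consists of $m$ hexagons and does not depend on $s$. Consider the sum of $\dim H^2(U,\chi)$ over those characters of order two for which this dimension is at least $5$. By Lemma \ref{lem pi2}, it is an invariant of the pair $(\pi_1,\pi_2)$.

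Every plane $S_a$ contains four special points. So by Lemma \ref{lem restr}, characters ramified along some $S_a$ do not contribute. If $\chi$ is ramified along two planes $R_i$ only, we delete one vertex from each hexagon as in the proof of Lemma \ref{lem other}. By Lemmas \ref{lem del} and \ref{lem forest}, $\dim H^2(U,\chi)$ does not depend on $s$. Finally, $\rho$ contributes $s$ by Theorem \ref{thm graph}. So the sum determines $s$.
\end{proof}

\section{Arrangements with highly connected universal cover}
\label{sec series}

\subsection{Series extension}

Fix $k\geq3$. We replace each of the six forms $f_j$ by $k$ new forms with sum $f_j$. In matroid theory this is called a series extension. Let
\[
E=\{(x,z)\in\C^4\times\C^{6k}\ |\ z_{j,1}+\dots+z_{j,k}=f_j(x),\ \ j=0,\dots,5\}.
\]
The equations $x_i=0$ and $z_{j,l}=0$ define an arrangement $\A^k_\ep$ of $6k+4$ hyperplanes in $\PP(E)=\PP^{6k-3}$. Denote its complement by $U^k_\ep$, and let $p:U_\ep^k\to T$ be the projection $(x,z)\mapsto x$.

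In a linear relation among the forms $x_i,z_{j,l}$ on $E$, the coefficient of $z_{j,l}$ does not depend on $l$. So these relations correspond bijectively to the relations among the forms $x_i,f_j$. The minimal dependent subsets of $\A^k_\ep$ are obtained from those of $\A_\ep$ by replacing each $f_j$ with $z_{j,1},\dots,z_{j,k}$. In particular, $\A_1^k$ and $\A_{-1}^k$ have isomorphic lattices.

The smallest dependent subsets are the six sets
\[
C_j=\{x_1,\dots,x_4,z_{j,1},\dots,z_{j,k}\}
\]
of size $k+4$. All other minimal dependent subsets have at least $2k+2>k+4$ elements. The span of $C_j$ contains no further form of the arrangement. Hence a general section of $\A^k_\ep$ of dimension $k+2$ is generic. A general section of dimension $k+3$ is nearly generic, with one special point for each $C_j$.

\subsection{Direct image under the sum map}

Let $G=(\C^\times)^k$, let $\Sigma:G\to\C$ be the sum of the coordinates, and let $\iota:\C^\times\to\C$ be the inclusion. We write $\underline\C$ for constant sheaves.

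\begin{lem}
\label{lem sum}
There is a finite-dimensional graded space $W$ with $W^0\neq0$ such that
\[
R\Sigma_*\underline\C\ \simeq\ (W\otimes\underline\C)\ \oplus\ R\iota_*\underline\C\,[1-k].
\]
\end{lem}

\begin{proof}
Over $\C^\times$ the map $\Sigma$ is a fibration. Its fiber is the complement of $k$ affine hyperplanes in general position in $\C^{k-1}$. The restriction from $H^i(G)$ to the cohomology of the fiber is an isomorphism for $i<k$, and the fiber has no cohomology in higher degrees, \cite{H, OS}. By homogeneity, the stalk of $R\Sigma_*\underline\C$ at $0$ is $H^\bullet(G)$. We obtain a distinguished triangle
\[
\delta[-k-1]\ \xrightarrow{\ u\ }\ \bigoplus_{i<k}H^i(G)\otimes\underline\C\,[-i]\ \longrightarrow\ R\Sigma_*\underline\C\ \longrightarrow
\]
where $\delta$ is the skyscraper sheaf of rank one at $0$. The group $\Hom(\delta,\underline\C[m])=H^m_{\{0\}}(\C)$ is nonzero only for $m=2$. So $u$ is given by a vector of $H^{k-1}(G)$.

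If $u$ were zero, the cohomology of $R\Sigma_*\underline\C$ with support in $0$ would have total dimension $2^k$. But this cohomology is $H^{\bullet-2}(\Sigma^{-1}(0))$. The variety $\Sigma^{-1}(0)$ is the product of $\C^\times$ and the complement of $k$ generic hyperplanes in $\PP^{k-2}$, so the total dimension is $2^k-2$. Thus $u\ne0$. The cone of a nonzero morphism $\delta[-2]\to\underline\C$ is $R\iota_*\underline\C$. The lemma follows, with $W$ a graded complement to the line spanned by $u$ in $\bigoplus_{i<k}H^i(G)$.
\end{proof}

For $I\subset\{0,\dots,5\}$, put $U_{\ep,I}=T-\bigcup_{j\in I}S_j$.

\begin{lem}
\label{lem formula}
For every rank one local system $\chi$ on $T$ we have
\[
H^\bullet(U^k_\ep,p^*\chi)\ \simeq\ \bigoplus_I H^\bullet(U_{\ep,I},\chi)\big[(1-k)|I|\big]\otimes W^{\otimes(6-|I|)} .
\]
\end{lem}

\begin{proof}
Normalize $x_4=1$ and consider $f=(f_0,\dots,f_5):T\to\C^6$. Let $\phi:Z\to\C^6$ be a smooth morphism and $\phi_T:Z_T\to T$ its pullback by $f$. The varieties $Z$ and $Z_T$ are smooth and their dimensions differ by three. So base change for $f^!$ gives
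\[
R\phi_{T*}\underline\C\simeq f^!R\phi_*\underline\C\,[6].
\]
The pullback of $\Sigma^6:G^6\to\C^6$ is $p$. The pullback of the open subset of $\C^6$ where the coordinates with indices in $I$ are nonzero is the inclusion $\iota_I:U_{\ep,I}\to T$. Now Lemma \ref{lem sum} and the K\"unneth formula give
\[
Rp_*\underline\C\simeq\bigoplus_I R\iota_{I*}\underline\C\,\big[(1-k)|I|\big]\otimes W^{\otimes(6-|I|)} .
\]
Tensor with $\chi$ and take cohomology.
\end{proof}

\subsection{Homotopy types}

\begin{thm}
\label{thm high}
For every $k\geq3$, the arrangements $\A^k_1$ and $\A^k_{-1}$ have isomorphic intersection lattices, and
\[
\pi_1(U^k_\ep)\simeq\Z^{6k+3},\qquad \pi_i(U^k_\ep)=0\quad\text{for }\ 2\leq i\leq k+1 .
\]
The complements $U^k_1$ and $U^k_{-1}$ are not homotopy equivalent.
\end{thm}

\begin{proof}
The lattices were compared above. The homotopy groups are computed by (i) and (ii) from a general section of dimension $k+2$.

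Let $\psi$ be a nontrivial character of $\A^k_\ep$. We claim that $\psi$ is pulled back from $T$ if and only if $\dim H^{k+2}(U^k_\ep,\psi)\geq2$. If $\psi$ is not pulled back, then some hyperplane $z_{j,l}=0$ is ramified. In a general section of dimension $k+3$ this hyperplane contains only one special point. By (ii) and Lemma \ref{lem restr}, the dimension is at most one. Conversely, let $\psi=p^*\chi$. For $|I|=1$, the space $U_{\ep,I}$ is the complement of five generic planes, so $H^3(U_{\ep,I},\chi)\ne0$. By Lemma \ref{lem formula}, the dimension is at least six.

It follows that the number
\[
\sum_\chi\dim H^\bullet(U^k_\ep,p^*\chi),
\]
where $\chi$ runs over the characters of $T$ of order two, is a homotopy invariant of $U^k_\ep$. We compute it by Lemma \ref{lem formula}. The terms with $|I|<6$ do not depend on $\ep$, by Lemma \ref{lem forest}. For $|I|=6$ we have $U_{\ep,I}=U_\ep$, and by Lemma \ref{lem restr} the cohomology of $\chi$ lies in degrees $2$ and $3$. Its total dimension is $2\dim H^2(U_\ep,\chi)$ minus the Euler characteristic of $U_\ep$, and the latter is determined by the lattice. By Corollary \ref{cor rho} and Lemma \ref{lem other}, the invariant is larger by two for $\ep=1$ than for $\ep=-1$.
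\end{proof}

\subsection{Remark}

Corollary \ref{cor rho} shows that the lattice does not determine the jump loci of rank one local systems in degree two, even for nearly generic arrangements. Our method says nothing about degree one, where the question is open, see \cite{S}. Also, in Theorem \ref{thm high} we do not claim that the first nonzero higher homotopy groups differ. We do not know whether the lattice of a nearly generic arrangement in $\PP^n$ determines the module $\pi_{n-1}$ when $n\geq4$.

\end{document}
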